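\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}

\begin{document}

\title{Upper Bound on the Stiffness Exponent of Two-Dimensional Ising Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defect energy $\Delta E\sim L^\theta$ of the Ising spin glass on the square
lattice is studied analytically. For bimodal ($\pm J$) disorder, ground-state
calculations give $\theta=0$, but the best proven upper bound has been the
surface bound $\theta\le 1/2$. We prove that this bound is {\em not} sharp:
there is a universal number $\theta_0<1/2$ such that the
periodic-antiperiodic defect energy is $O(L^{\theta_0})$. The result holds for
every symmetric distribution of the bonds with a finite sixth moment, discrete
or continuous, and it holds for the defect free energy at every temperature.
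The proof combines a switching inequality, which compares two arbitrary
boundary conditions, with the rotational symmetry of the lattice. It does not
give a numerical value for $\theta_0$.
\end{abstract}

\maketitle

The stability of spin-glass order is usually judged from the stiffness exponent
$\theta$, which describes how the energy of a domain wall varies with the system
size $L$~\cite{mcmillan,bray,fisher}. In two dimensions it is known accurately
from exact ground states. Hartmann and Young~\cite{hy} found
$\theta=-0.282(2)$ for Gaussian bonds, whereas for $\pm J$ bonds the defect
energy saturated, so that $\theta=0$. The dependence on the distribution was
examined further by Amoruso {\em et al.}~\cite{amoruso}, and Khoshbakht and
Weigel~\cite{kw} have since reached $10\,000^2$ spins, obtaining
$\theta=-0.2793(3)$ in the Gaussian case. Much less has been proved. Fisher and
Huse~\cite{fisher} argued that $\theta\le(d-1)/2$ in $d$ dimensions, because the
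variance of the defect energy should not exceed the area of a cross section.
This surface bound was established by Aizenman and Fisher and by Newman and
Stein, as described in Ref.~\cite{answ}; see also Refs.~\cite{cgg,wang}. To our
knowledge it has never been improved for the $\pm J$ model. One obstacle is that
it is attained by $L$ uncoupled $\pm J$ rings, for which the energy change is a
sum of $L$ independent terms $\pm2$. An improvement must therefore use more than
the independence and the symmetric signs of the bonds.

Here we lower the exponent in the surface bound for the square lattice. The
argument needs no smoothness of the distribution and no restriction on the
temperature, so it applies in particular to the ground states of the $\pm J$
model.

The Hamiltonian is
\begin{equation}
{\cal H}=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j ,
\end{equation}
with spins $S_i=\pm1$ on an $L\times L$ square lattice and independent,
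identically distributed nearest-neighbor couplings. The boundary conditions are
periodic in the $x$-direction and either free, as in Ref.~\cite{hy}, or periodic
in the $y$-direction. Let $\delta E$ be the change in the free energy at
temperature $T$ when the $x$-direction is made antiperiodic (P-AP). At $T=0$,
free energy means ground-state energy. We write $\E$ and $\Prob$ for averages and
probabilities over the disorder, and put $\Delta E=\E|\delta E|$.

\medskip
\noindent{\bf Theorem.} {\em There is a universal constant $\theta_0<1/2$ with
the following property. For every symmetric distribution with $\E J^6<\infty$
and every $T\ge0$, there is a constant $C_1$ such that, for all $L$,}
\begin{equation}
\Delta E\le\left(\E|\delta E|^5\right)^{1/5}\le C_1L^{\theta_0}.
\label{main}
\end{equation}

The idea is as follows. If the exponent could be arbitrarily close to $1/2$,
then on large scales the system would behave like a collection of straight rigid
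strings with random signs. These signs could be aligned from far away, turning
the center of almost any box into a deep valley of the energy. However, a
switching inequality shows that a box permits this with probability at most
$1/2$, whatever is done outside it.

To make this precise we need a local version of the defect energy. Label the
plaquettes by the points of $\mathbb Z^2$, and let $|\cdot|$ be the maximum norm.
The box $\Lambda(x,r)$ consists of the plaquettes $y$ with $|y-x|\le r$, together
with their bonds and sites. A {\em boundary condition} is an arbitrary real
function $h$ of the spins on the perimeter, which is added to ${\cal H}$. Let
$\Phi(J)$ be the resulting free energy.

Given a set $A$ of an even number of plaquettes, choose a set $\pi$ of interior
bonds such that $A$ is the set of plaquettes containing an odd number of bonds of
$\pi$. Let $J^\pi$ be $J$ with the signs on $\pi$ reversed, and define
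\begin{equation}
F(A)=\Phi(J^\pi)-\Phi(J),\qquad F^A(B)=F(A+B)-F(A),
\end{equation}
where $+$ between sets is the symmetric difference. We write $F(uv)$ or $F(u,v)$
for $F(\{u\}+\{v\})$. Two choices of $\pi$ differ by a gauge transformation on
interior sites, so $F(A)$ depends only on $A$. It is the free energy of the
disorder operators of Kadanoff and Ceva~\cite{kc}. We call the replacement of
$F$ by $F^A$ a {\em flip}. Two facts will be used throughout:
\begin{enumerate}
\item[(i)] $F^A$ is the function $F$ of the sample $J^\pi$. Hence $F^A$ has the
same distribution as $F$.
\item[(ii)] If a box is part of a larger system and the couplings outside it are
held fixed, then summing over the outside spins produces a boundary condition.
\end{enumerate}
The definitions also give
\begin{equation}
F^B(B)=-F(B),\qquad F^A(B)-F(B)=F^B(A)-F(A).
\label{mixed}
\end{equation}

For the box $\Lambda(0,2r)$ define
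\begin{equation}
w(r)=\sup_{h}\ \sup_{|v|\le r}\ \sup_{t>0}\ t\,\Prob\big(|F(0v)|>t\big)^{1/6},
\end{equation}
where $h$ is nonrandom. This is finite, because $|F(A)|\le2\sum_\pi|J_{ij}|$. We
shall prove that, for a universal $\theta_0\in(0,1/2)$,
\begin{equation}
\sup_{r\ge1}\ w(r)\,r^{-\theta_0}<\infty .
\label{local}
\end{equation}
This implies the theorem. Indeed, reverse the column of wrap-around bonds one
piece at a time. At distance $y$ from the nearer free edge, take a piece of
length $r=\lfloor y/4\rfloor$. By (i) and (ii), its contribution has
fifth-moment norm at most a constant times $w(r)$. The lengths decrease
geometrically toward the edges, where a bounded number of bonds remain, so the
sum is $O(L^{\theta_0})$. On the torus a bounded number of pieces of length at
most $L/8$ suffices.

We first derive the switching inequality. Exchanging a path between two
configurations is a familiar device for Ising models~\cite{ghs,aizenman} and for
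matchings~\cite{dw}. Here we stop the path on a contour, so that the two boundary
conditions need not be related. In the box $\Lambda(0,r)$, let $\pi_0$ be the set
of bonds crossed by a straight path from plaquette $0$ to the outside. Let $F$
refer to the couplings $J$ with a boundary condition $h$, and let $F'$ refer to
$J'=J^{\pi_0}$ with any other boundary condition $h'$. Then
\begin{equation}
\min_{|z|=r}\big[F(0z)+F'(0z)\big]\le T\ln(8r).
\label{switch}
\end{equation}

To see this, take configurations $S$ and $S'$ of the two systems. Mark a bond if
$S_iS_jS'_iS'_j$ equals $-1$ and the bond is not in $\pi_0$, or if it equals $+1$
and the bond is in $\pi_0$. Plaquette $0$ has an odd number of marked bonds, and
every other plaquette has an even number. Hence a self-avoiding path $\gamma$
crossing only marked interior bonds leads from $0$ to a plaquette $z$ with
$|z|=r$. Choose it by a fixed rule depending only on the products $S_iS'_i$. On a
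marked bond the energies of the two systems are opposite. Reversing the couplings
on $\gamma$ in both systems therefore preserves the total energy.

Now apply to both systems the gauge transformation that moves $\gamma$ to a fixed
reference path from $0$ to $z$. The perimeter spins are unchanged. So are the
products $S_iS'_i$, which means that the whole operation is injective. Thus
\[
1\le\sum_{|z|=r}e^{-[F(0z)+F'(0z)]/T},
\]
and there are $8r$ terms. This proves Eq.~(\ref{switch}) for $T>0$. For $T=0$,
take $S$ and $S'$ to be ground states.

Let $z^\perp$ be $z$ rotated by $90^\circ$, and let $g$ satisfy
$g(z)+g(z^\perp)\ge T\ln(8r)$ on the contour $|z|=r$. Then
\begin{equation}
\Prob\big(\text{there is an $h$ with } F(0z)>g(z)\text{ for all }|z|=r\big)\le\tfrac12 .
\label{half}
\end{equation}
Indeed, by Eq.~(\ref{switch}) this event for $J$ excludes the corresponding event
for $J'$ with $g(z^\perp)$ in place of $g(z)$. The two events have equal
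probability, by the sign symmetry and the rotational symmetry of the disorder.
The event in Eq.~(\ref{half}) depends only on the couplings in the box, so such
events are {\em independent} for disjoint boxes.

Next we describe the scaling limit that would exist if Eq.~(\ref{local}) failed.
From now on $C$ and $c$ denote positive absolute constants. Consider random
functions $F$ on the finite even subsets of $\mathbb Q^2$, with
$F(\emptyset)=0$, such that $z\mapsto F(B+\{z\})$ extends continuously to
$\mathbb R^2$ for each odd set $B$. Convergence will mean locally uniform
convergence of each of these countably many functions. Points and box sizes are
rational, except for the variable $z$ running over a contour.

Let $g$ be continuous on the contour $|z|=\rho$, with $g(z)+g(z^\perp)>0$ there.
We call $p$ a {\em $g$-valley} if some even set $A$, lying outside the closed
square of half-side $\rho$ about $p$, satisfies
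\[
F^A(p,p+z)>g(z)\qquad\text{for all }|z|=\rho .
\]
Put $V(u,v)=\E F(uv)^2$, and let $e_1,e_2$ be the unit vectors. We call $F$
{\em admissible} if it has the following four properties:
\begin{enumerate}
\item[(a)] Its distribution is invariant under flips and translations.
\item[(b)] $\E|F(uv)|^5\le C|u-v|^{5/2}$.
\item[(c)] $V(0,ke_1)+V(0,ke_2)\ge ck$ for all integers $k\ge1$.
\item[(d)] For every such $\rho$ and $g$, if the closed squares of half-side
$\rho$ about $p_1,\dots,p_m$ and of half-side $2|u-v|$ about $u$ are disjoint,
then
\[
\Prob\big(|F(uv)|>t\text{ and all the }p_i\text{ are $g$-valleys}\big)
\le C\,2^{-m}|u-v|^3/t^6 .
\]
\end{enumerate}
We show first that failure of Eq.~(\ref{local}) produces an admissible field, and
then that there is none.

Suppose, then, that for every integer $j\ge20$ there are a distribution and a
temperature for which $w(r)r^{-\alpha}$ is unbounded, where $\alpha=1/2-1/j$. We
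suppress the index $j$. There are arbitrarily large $R$ such that
\[
w(R)\ge R^\alpha,\qquad w(r)\le w(R)(r/R)^\alpha\quad\text{for all }r\le R .
\]
In $\Lambda(0,2R)$ choose $h$, $v$ and $a>0$ such that $X=F(0v)$ and
$q=\Prob(|X|>a)$ satisfy $aq^{1/6}\ge w(R)/2$. If $|y-y'|\le r\le R$ and
$\Lambda(y,2r)\subset\Lambda(0,2R)$, then (i) and (ii) give, for every $A$,
\begin{equation}
\Prob\big(|F^A(yy')|>t\big)\le64\,q\,\big[a(r/R)^\alpha/t\big]^6 .
\label{tail}
\end{equation}
For $A=\emptyset$ this also holds conditionally on the couplings outside
$\Lambda(y,2r)$. Integrating the tail shows that, for $1\le k\le5$ and any event
${\cal E}$ of probability at most $Cq$,
\begin{equation}
\E\big[|F^A(yy')|^k;\,{\cal E}\big]\le Cq\,\big[a(r/R)^\alpha\big]^k .
\label{mom}
\end{equation}

Since $q$ may be small, we reweight the samples. Let $G=0$ for $|X|\le a/4$ and
$G=1$ for $|X|\ge a/2$, with linear interpolation in between. By
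Eq.~(\ref{tail}),
\[
q\le\E G\le\Prob(|X|>a/4)\le Cq .
\]
Define $\Et[\,\cdot\,]=\E[G\,\cdot\,]/\E G$. We write $X^A$ and $G^A$ for the
values of $X$ and $G$ after the flip $A$.

Let $A_1,A_2,\dots$ be the pairs of consecutive points in any finite sequence
leading from $0$ to $v$. Let $\psi$ be the odd function that equals $0$ on
$[0,a/2]$, equals $1$ on $[a,\infty)$ and is linear in between. Performing all
the flips $A_i$ reverses the sign of $X$, so $\psi(X)$ has mean zero on the
hypercube generated by these flips. The Poincar\'e inequality on the hypercube,
together with (i), gives
\begin{equation}
q\le\E\,\psi(X)^2\le\frac14\sum_i\E\big[\psi(X)-\psi(X^{A_i})\big]^2
\le\frac2{a^2}\sum_i\E\big[G\,(X-X^{A_i})^2\big]
\le\frac8{a^2}\sum_i\E\big[G\,F(A_i)^2\big].
\label{poincare}
\end{equation}
In the third inequality we used that a term vanishes unless $G=1$ or
$G^{A_i}=1$. In the fourth we used $X-X^{A_i}=F(A_i)-F^{0v}(A_i)$ and $G^{0v}=G$.
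Hence $\sum_i\Et F(A_i)^2\ge ca^2$.

Fix a small absolute constant $\kappa$, and let $\ell\le\kappa R$. Choose the
sequence that jumps from $0$ to a uniformly random point $y$ with
$|y|\le\kappa R$, moves by horizontal and then vertical steps of length $\ell$ to
within $\ell$ of $y+v$, and finally jumps to $v$. By Eq.~(\ref{mom}) the two
jumps contribute at most $Ca^2\kappa^{0.9}$, which is less than half of the lower
bound if $\kappa$ is small. There are at most $2R/\ell$ other steps. Let $x$ be
an independent, uniformly random plaquette with $|x|\le3R/2$, and include the
average over $x$ in $\Et$. The distribution of each endpoint of a step is bounded
by $C\kappa^{-2}$ times that of $x$, so
\begin{equation}
\Et F(x,x+\ell e_1)^2+\Et F(x,x+\ell e_2)^2\ge c\,a^2\ell/R .
\label{lower}
\end{equation}

Choose a multiple $s$ of $j!$ with $j/2\le R/s\le j$, and set
\[
b=a\sqrt{s/R},\qquad F_j(A)=F(x+sA)/b .
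\]
Since $b\ge R^\alpha/(2\sqrt j)$, we can take $R$ so large that $s$ exists and
$b\ge jT\ln R$. For each fixed rational $A$, $F_j(A)$ is defined once $j$ is
large. We interpolate $z\mapsto F_j(B+\{z\})$ bilinearly between lattice points.
Because $(R/s)^{1/2-\alpha}\le j^{1/j}\le2$, Eq.~(\ref{mom}) bounds the fifth
moments of its increments under $\Et$ by $C|z-z'|^{5\alpha}$ on any bounded
region. As $5\alpha\ge9/4>2$, the Kolmogorov--Chentsov criterion~\cite{kallenberg}
gives a subsequence along which $F_j$ converges in distribution. We now check
that the limit is admissible.

Property (b) follows from the moment bound. Property (c) follows from
Eq.~(\ref{lower}) with $\ell=ks$, since the fifth moments are bounded.
Translation invariance holds because $x$ is uniform and $s/R\to0$. For flip
invariance put $A'=x+sA$. By Eqs.~(\ref{mixed}) and (\ref{mom}), splitting $A'$
into pairs,
\[
\E|G^{A'}-G|\le\frac4a\,\E\Big[|F(A')-F^{0v}(A')|;\ \max(|X|,|X^{A'}|)>a/4\Big]
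=O\big(q\,(s/R)^\alpha\big)=o(q).
\]
Thus the reweighted measure is asymptotically invariant under the flip, which
proves (a).

For (d), a flip outside a box can be carried out without touching the bonds of
the box. By (ii) it only changes the boundary condition. A $g$-valley of $F_j$
therefore implies the event in Eq.~(\ref{half}) for the corresponding box, with
radius $\rho s$ and function $b\,g(z/s)$. The condition on this function holds
for large $j$, because $b\ge jT\ln R$. The $m$ box events are independent, and
they depend only on couplings outside the box about $u$. Applying the conditional
form of Eq.~(\ref{tail}) and dividing by $\E G\ge q$ gives (d) for $F_j$, with
$|u-v|^{6\alpha}$ in place of $|u-v|^3$. If only finitely many sets $A$ are
allowed in the definition of a valley, the event is open, so the bound passes to
the limit. Increasing the collection of sets $A$ then gives (d).

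Now we turn to the second half of the proof, and assume that an admissible field
$F$ exists. For each integer $k\ge1$, the field $F(kA)/\sqrt k$ is admissible
with the same constants. By (a) and (b) these fields are tight, and their limits
in distribution are again admissible. We use two such limits to simplify $F$.

For three points write $f_1=F(uv)$, $f_2=F(vu')$ and $f_3=F(uu')$. Flips map
$f_1$, $f_2$ and $f_3$ to $f_3-f_2$, $f_3-f_1$ and $f_2-f_1$, respectively.
Moreover,
\[
(f_1+f_2-f_3)^2=(f_3-f_2)^2+(f_3-f_1)^2-(f_2-f_1)^2+f_1^2+f_2^2-f_3^2 .
\]
Taking averages gives
\begin{equation}
\E\big[F(uv)+F(vu')-F(uu')\big]^2=2\big[V(u,v)+V(v,u')-V(u,u')\big].
\label{triangle}
\end{equation}
So $V$ obeys the triangle inequality, and $V(0,kz)/k$ converges to a seminorm
$\bar\mu(z)$, which is nonzero by (c). Replacing $F$ by a rescaled limit, we may
assume that $V(u,v)=\bar\mu(v-u)$. Then Eq.~(\ref{triangle}) shows that, with
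probability one,
\begin{equation}
F^A(uu')=F^A(uv)+F^A(vu')\qquad\text{for all $A$ and all }v\in[u,u'] .
\label{add}
\end{equation}

Identify a segment with its pair of endpoints. Equation (\ref{add}) implies a
{\em sign rule}: flipping a segment $I$ reverses $F^A(I)$ and leaves $F^A(I')$
unchanged for every non-overlapping segment $I'$ on the same line. For adjacent
segments this restates Eq.~(\ref{add}). For separated segments, apply the
adjacent case to the gap and to the union of the gap with $I'$, and subtract.

Divide a segment $I$ into consecutive pieces $I_1,\dots,I_n$. For any even set
$B$, define vectors $Y$, $Y^B$ and $U(B)$ in $\mathbb R^n$, and a number $U_0(B)$,
by
\[
Y_i=F(I_i),\quad Y_i^B=F^B(I_i),\quad U(B)=\tfrac12(Y-Y^B),\quad
U_0(B)=\tfrac12\big[F(B)+F^I(B)\big].
\]
For signs $\epsilon_i=\pm1$, let $A(\epsilon)$ be the sum of the $I_i$ with
$\epsilon_i=-1$. The sign rule and Eq.~(\ref{mixed}) give
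\begin{equation}
F^{A(\epsilon)}(B)=U_0(B)+\sum_{i=1}^n\epsilon_iU_i(B),\qquad
\big\langle F^{A(\epsilon)}(B)^2\big\rangle=U_0(B)^2+\|U(B)\|^2 .
\label{linear}
\end{equation}
Here $\langle\cdots\rangle$ is the uniform average over the signs, and
$\|\cdot\|$ is the Euclidean norm.

Apply this to the steps $I_i=[u+(i-1)z,\,u+iz]$. By the ergodic
theorem~\cite{kallenberg}, $k^{-1}\sum_{i\le k}Y_i^2$ converges almost surely and
in mean to a limit $\mu_u(z)$. Equation (\ref{linear}) gives
\[
\sum_{i\ge1}\E(Y_i-Y_i^B)^2\le4\,\E F(B)^2<\infty ,
\]
so this limit is unchanged by every flip. Let $V_*(u,v)$ be the conditional
expectation of $F(uv)^2$ given all flip-invariant events. Equation
(\ref{triangle}) also holds for these conditional expectations. Hence $V_*$ obeys
the triangle inequality and is additive along lines, and
\[
\mu_u(z)=\lim_{k\to\infty}V_*(u,u+kz)/k\qquad\text{in mean.}
\]
The triangle inequality now shows that $\mu_u=\mu$ does not depend on $u$, and
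that $\mu$ is a random seminorm. It is unchanged by flips and translations of
$F$, and $\E\mu=\bar\mu$.

Let $Q_K(uv)$ be the sum of $F(I')^2$ over the $K$ equal pieces $I'$ of $[u,v]$.
For the field $F(kA)/\sqrt k$, with $k$ a multiple of $K$, each piece consists of
$k/K$ steps $z=v-u$. By the sign rule, the signs of the $Y_i$ are independent and
symmetric given their magnitudes. The mean square of
$Q_K(uv)-k^{-1}\sum_iY_i^2$ is therefore at most $2\E Y_1^4/K$. Take a joint limit
of the rescaled field and $\mu$ along a subsequence of the factorials, and call
the limiting field $F$ again. It is admissible and still has
$V(u,v)=\bar\mu(v-u)$, so Eqs.~(\ref{add}) and (\ref{linear}) remain valid. The
joint distribution of $(F,\mu)$ is invariant under flips and translations of $F$,
and now
\begin{equation}
\E\big|Q_K(uv)-\mu(v-u)\big|\le C|u-v|/\sqrt K .
\label{qv}
\end{equation}

The main step is to show that distant flips create valleys. We claim that, for
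every $\eta\in(0,1)$ and all sufficiently large $M$, with probability at least
$1-\eta$ there is an even set $A$ outside the square $|z|\le1$ such that
\begin{equation}
\sup_{|z|=1}\big|F^A(0z)/M-\mu(z)\big|\le\eta .
\label{valley}
\end{equation}
To construct $A$, put $o=(0,2)$ and $e=(1,\sigma)$, with $\sigma\in(0,1)$
rational. Let $I$ be the segment with endpoints $o_\pm=o\pm le$, which misses the
square, and divide it into $n$ equal pieces. We establish three estimates and
then choose the signs.

First, $U_0$ can be made small. Let $u$ lie in the square and $u'$ on $I$.
Applying Eq.~(\ref{add}) to $F^{uu'}(o_-o_+)$ gives
\[
U_0(uu')=\tfrac12\big[F(uo_-)+F(uo_+)-F(o_-o_+)\big].
\]
By Eq.~(\ref{triangle}),
\[
\E\,U_0(uu')^2=\tfrac12\big[\bar\mu(le+u-o)+\bar\mu(le-u+o)-2\bar\mu(le)\big].
\]
As $l\to\infty$, the limit of this expression is at most twice the jump in the
slope of the convex function $\sigma\mapsto\bar\mu(1,\sigma)$. Only finitely many
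jumps in $(0,1)$ exceed any given positive number. If $u,v$ lie in the square and
$v-u$ is not parallel to $e$, their line meets $I$ at a point $u'$ once $l$ is
large, and Eq.~(\ref{add}) gives $U_0(uv)=\pm[U_0(uu')-U_0(vu')]$. Thus, for any
finite collection of pairs in the square, we can choose $\sigma$ and $l$ to make
every $\E\,U_0(uv)^2$ as small as we wish.

Second, $\|U(0z)\|^2$ is close to $\mu(z)$. By Eq.~(\ref{qv}), as $n\to\infty$,
\begin{equation}
\|Y^B\|^2\to\mu(2le)\quad\text{in mean, for every }B .
\label{same}
\end{equation}
Let $B_1,\dots,B_K$ be the equal pieces of $[0,z]$. Since
$U_i(B)=\frac12[F(B)-F^{I_i}(B)]$, the sign rule shows that $U$ is additive over
these pieces. For $k\ne k'$ it follows that
\[
8\,U(B_k)\cdot U(B_{k'})=\|Y^{B_k+B_{k'}}\|^2-\|Y^{B_k}\|^2-\|Y^{B_{k'}}\|^2+\|Y\|^2\to0 .
\]
Hence $\|U(0z)\|^2-\sum_k\|U(B_k)\|^2\to0$ in mean. Summing Eq.~(\ref{linear})
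over the pieces and applying Eq.~(\ref{qv}) to each $F^{A(\epsilon)}$, we obtain
\begin{equation}
\limsup_{n\to\infty}\E\Big|\,\|U(0z)\|^2-\mu(z)\Big|
\le\frac C{\sqrt K}+\sum_{k=1}^K\E\,U_0(B_k)^2 .
\label{point}
\end{equation}

To make this uniform in $z$, let $\omega_A(\delta)$ be the modulus of continuity
of $z\mapsto F^A(0z)$ on the square. By Eq.~(\ref{linear}),
\begin{equation}
\|U(0z)-U(0z')\|^2\le\big\langle\omega_{A(\epsilon)}(\delta)^2\big\rangle
\qquad\text{for }|z-z'|\le\delta .
\label{modulus}
\end{equation}
The mean of the right side is $\E\,\omega_\emptyset(\delta)^2$. It does not depend
on $\sigma$, $l$ or $n$, and by (b) and the Kolmogorov--Chentsov estimate it is
finite and tends to zero with $\delta$. Also $U(0z)=0$ at $z=0$, and $\mu$ is
continuous. We therefore choose, in this order, a finite mesh on the contour,
then $K$, and then $\sigma$ and $l$. Equations (\ref{point}) and (\ref{modulus})
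show that $\sup_{|z|=1}\big|\,\|U(0z)\|^2-\mu(z)\big|$ can be made as small as we
wish in probability, for all large $n$.

Third, we have the identity
\[
Y\cdot U(0z)=\|U(0z)\|^2+\tfrac14\big(\|Y\|^2-\|Y^{0z}\|^2\big).
\]
With $\sigma$ and $l$ fixed, the last term tends to zero for each $z$ by
Eq.~(\ref{same}). The convergence is uniform in $z$, in probability, because this
term equals $Y\cdot U-\|U\|^2$, Eq.~(\ref{modulus}) holds, and $\E\|Y\|^2$ does
not depend on $n$. We can thus fix $\sigma$ and $l$ so that, for all large $n$,
\begin{equation}
\Prob\Big(\sup_{|z|=1}\big|Y\cdot U(0z)-\mu(z)\big|>\eta/2\Big)\le\eta/3 .
\label{drift}
\end{equation}

Given $F$, now choose the signs $\epsilon_i$ independently with means
$\lambda_i=MY_i$. If some $|MY_i|$ exceeds $1$, take all $\lambda_i=0$ instead.
This exception has probability less than $\eta/3$ for large $n$, since
$\sum_i\E Y_i^4=O(1/n)$ by (b). According to Eq.~(\ref{linear}),
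\[
F^{A(\epsilon)}(0z)=\lambda\cdot U(0z)+\Big[U_0(0z)+(\epsilon-\lambda)\cdot U(0z)\Big].
\]
Put $C_0=\E\sup_{|z|=1}|F(0z)|$, which is finite. The supremum of $|U_0|$ has mean
at most $C_0$. For the other term in the bracket we use the standard
symmetrization argument~\cite{lt}. Replacing $\lambda$ by an independent copy
$\epsilon'$ of $\epsilon$ can only increase the mean supremum. The differences
$\epsilon_i-\epsilon_i'$ are independent, symmetric and bounded by $2$. By
convexity, the mean supremum is then at most twice that of $|\tau\cdot U|$, where
$\tau$ is a vector of uniform random signs. Since
\[
\tau\cdot U=\tfrac12\big[F^{A(\tau)}-F^{A(-\tau)}\big],
\]
the latter is at most $C_0$. The supremum of the bracket therefore has mean at
most $3C_0$. If $M\ge18C_0/\eta^2$, it exceeds $M\eta/2$ with probability at most
$\eta/3$. Together with Eq.~(\ref{drift}), this proves Eq.~(\ref{valley}).

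It remains to compare Eq.~(\ref{valley}) with property (d). Since
$\E\mu\ne0$, the support of the distribution of $\mu$ contains a nonzero seminorm
$\mu_0$. A nonzero seminorm cannot vanish on both $z$ and $z^\perp$, so
\[
\zeta=\min_{|z|=1}\big[\mu_0(z)+\mu_0(z^\perp)\big]>0 .
\]
The event ${\cal G}$ that $|\mu-\mu_0|<\zeta/8$ on the contour $|z|=1$ has
positive probability, and $\mu\ne0$ on ${\cal G}$. By Eq.~(\ref{qv}), there are
$u$, $v$ and $t>0$ for which
\[
c_0=\Prob\big({\cal G},\ |F(uv)|>t\big)>0 .
\]
Choose $m$ so large that the bound in (d) is less than $c_0/2$, and choose $m$
widely separated points $p_i$ far from $u$. Next take
$\eta\le\min(\zeta/8,\,c_0/2m)$, take $M$ as in Eq.~(\ref{valley}), and set
\[
g=M(\mu_0-\zeta/4),\qquad\text{so that}\qquad g(z)+g(z^\perp)\ge M\zeta/2>0 .
\]
On ${\cal G}$, Eq.~(\ref{valley}) translated to $p_i$ makes $p_i$ a $g$-valley.
The event in (d) thus has probability at least $c_0-m\eta\ge c_0/2$, which is a
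contradiction. No admissible field exists, so Eq.~(\ref{local}) holds with
$\theta_0=1/2-1/j$ for some $j$ that is independent of the distribution and the
temperature. This proves the theorem.

To conclude, we have shown that the P-AP defect energy of the Ising spin glass on
the square lattice grows with an exponent strictly below the surface value $1/2$.
The same exponent $\theta_0$ serves for $\pm J$, diluted and continuous symmetric
distributions at all temperatures. Equation (\ref{local}) gives the same bound
for the free energy of reversing the frustration of two plaquettes, uniformly
over boundary conditions that do not depend on the couplings in the box. Rotational
symmetry enters only through Eq.~(\ref{half}), and this is the step that fails
for uncoupled rings. The proof uses compactness and gives no value for
$\theta_0$. It does not establish the numerical result $\theta=0$ for the $\pm J$
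model, and it does not cover the second (F-DW) boundary condition of
Ref.~\cite{hy}, which depends on the ground state.

\begin{thebibliography}{99}

\bibitem{mcmillan} W.~L. McMillan, Phys. Rev. B {\bf 30}, 476 (1984).

\bibitem{bray} A.~J. Bray and M.~A. Moore, J. Phys. C {\bf 17}, L463 (1984).

\bibitem{fisher} D.~S. Fisher and D.~A. Huse, Phys. Rev. Lett. {\bf 56}, 1601
(1986); Phys. Rev. B {\bf 38}, 386 (1988).

\bibitem{hy} A.~K. Hartmann and A.~P. Young, Phys. Rev. B {\bf 64}, 180404(R)
(2001).

\bibitem{amoruso} C. Amoruso, E. Marinari, O.~C. Martin, and A. Pagnani,
Phys. Rev. Lett. {\bf 91}, 087201 (2003).

\bibitem{kw} H. Khoshbakht and M. Weigel, Phys. Rev. B {\bf 97}, 064410 (2018).

\bibitem{answ} L.-P. Arguin, C.~M. Newman, D.~L. Stein, and J. Wehr,
J. Stat. Phys. {\bf 156}, 221 (2014).

\bibitem{cgg} P. Contucci, C. Giardin\`a, and C. Giberti, {\em Interaction-flip
identities in spin glasses}, arXiv:0811.2472.

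\bibitem{wang} H. Wang, K. Zhu, and M. Chueng, {\em Boundary free energies in
disordered Ising models}, arXiv:2607.18326. This work gives the surface bound for
general symmetric couplings of finite variance, including $T=0$.

\bibitem{kc} L.~P. Kadanoff and H. Ceva, Phys. Rev. B {\bf 3}, 3918 (1971).

\bibitem{ghs} R.~B. Griffiths, C.~A. Hurst, and S. Sherman, J. Math. Phys.
{\bf 11}, 790 (1970).

\bibitem{aizenman} M. Aizenman, Commun. Math. Phys. {\bf 86}, 1 (1982).

\bibitem{dw} A.~W.~M. Dress and W. Wenzel, Appl. Math. Lett. {\bf 4}, 55 (1991).

\bibitem{kallenberg} O. Kallenberg, {\em Foundations of Modern Probability}, 2nd
ed. (Springer, New York, 2002). We use the following form of the
Kolmogorov--Chentsov criterion. If continuous random functions on a planar square
satisfy $\E|f(z)-f(z')|^5\le C|z-z'|^{2+\beta}$ with $\beta>0$, then the fifth
moment of their modulus of continuity is bounded by a constant times a positive
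power of the distance. If their values at one point are also tight, the family is
tight.

\bibitem{lt} M. Ledoux and M. Talagrand, {\em Probability in Banach Spaces}
(Springer, Berlin, 1991).

\end{thebibliography}
\end{document}
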